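\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}

\newcommand{\ld}{\mathrm{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sn}{\mathsf{n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
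\newtheorem{remark}[theorem]{Remark}

\title{Sharp integrability criteria for measure equivalence between amenable locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correia and Paucar showed that the volume growth $V$ and the isoperimetric profile $j$ limit the integrability of measure equivalence cocycles between unimodular compactly generated groups. We sharpen their obstructions to integral tests and prove a converse. For any two non-compact amenable such groups and $0<p<1$, there is an $(\ld^p,\ld^0)$ coupling from $G$ to $H$ as soon as
$\int_1^\infty r^{p-1}/j_G(V_H(r))\dd r$ is finite. This condition is also necessary if the Coulhon--Saloff-Coste inequality is sharp for one of the two groups. For couplings to $\Z$ we determine all admissible concave functions. An example shows that, for general pairs, growth and isoperimetry are not the only obstructions.
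\end{abstract}

{\small\noindent\textbf{Keywords:} Quantitative measure equivalence, amenable groups, isoperimetric profile, volume growth, random partitions.

\noindent\textbf{MSC-classification:} Primary 37A20; Secondary 22D05, 20F65, 20F69.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two groups $G$ and $H$ are \emph{measure equivalent}, in the sense of Gromov, if they have commuting actions on a measure space, each with a fundamental domain of finite measure. Such a \emph{coupling} produces cocycles $\alpha\colon G\times X_H\to H$ and $\beta\colon H\times X_G\to G$. It is \emph{$(\varphi,\psi)$-integrable} if $\varphi(|\alpha(s,\cdot)|)$ and $\psi(|\beta(s,\cdot)|)$ are integrable, uniformly over generators $s$. The symbol $\ld^p$ stands for $t\mapsto t^p$, and $\ld^0$ for no condition.

\emph{All groups that we couple are non-compact, unimodular, locally compact, second countable and compactly generated.} The amenable ones are all measure equivalent \cite{KKR}, so the question is which integrability can be achieved. Write $V_G$ for the volume growth and $j_G$ for the $\ld^1$-isoperimetric profile. Correia and Paucar proved the following, extending results of Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLMT} and of Correia \cite{Cor} on discrete groups.

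\begin{theorem}[{\cite[Theorems A, C, D, E]{CP}}]\label{th:CP}
Let $\varphi$ be increasing, and suppose that there is a $(\varphi,\ld^0)$-integrable coupling from $G$ to $H$. If $\varphi$ is subadditive, then $V_G\preccurlyeq V_H\circ\varphi^{-1}$. If $t/\varphi(t)$ is non-decreasing, then $\varphi\circ j_H\preccurlyeq j_G$. Under regularity assumptions, the critical functions $V_G^{-1}\circ V_H$ and $j_G\circ j_H^{-1}$ are not attained when they are sublinear.
\end{theorem}

Couplings that come close to these bounds have been built for particular families: free abelian groups and lamplighters \cite{DKLMT}, Brieussel--Zheng groups with target $\Z$ \cite{Esc}, nilpotent groups \cite{DLT}, and halo products \cite{CD}. The finest threshold that we know of is due to Jiao \cite{Jiao}, who decided which products of a power with powers of iterated logarithms are achievable from $\Z^n$ to $\Z^m$, $n>m$. Our existence theorem applies to every pair of amenable groups. To our knowledge it is new for finitely generated groups as well.

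\paragraph{Obstructions at every scale.}
Given a coupling, let $\Delta$ be the random variable $|\alpha(s,x)|$, where $(s,x)$ is uniform in $S_G^2\times X_H$ and $S_G$ is the generating set of $G$. Put $\ell(r)=\E\min(1,\Delta/r)$.

\begin{theoremletter}\label{th:A}
For every coupling from $G$ to $H$ there is $c>0$ such that, for all $r\geq1$ and $v>0$,
\[
\ell(r)\geq\frac{c}{V_G^{-1}(V_H(r))}\qquad\text{and}\qquad \ell(j_H(v))\geq\frac{c}{j_G(v)}.
\]
\end{theoremletter}

This contains Theorem~\ref{th:CP} (see Remark~\ref{rem:CP}). Its advantage is that it can be integrated over all scales. For integer lattices, such a summation already appears in \cite{Jiao}.

\paragraph{The converse.}
A \emph{gauge} is a continuous, concave, non-decreasing function $\varphi$ on $[0,\infty)$ with $\varphi(0)=0$. The functions in the first two assertions of Theorem~\ref{th:CP} are within constant factors of gauges on $[1,\infty)$. A non-decreasing function $f$ is \emph{strongly sublinear} if there are $C$ and $q<1$ with $f(Kt)\leq CK^qf(t)$ for all $K,t\geq1$.

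The Coulhon--Saloff-Coste inequality \cite{CSC} states that $j_G\preccurlyeq V_G^{-1}$. We call $G$ \emph{tight} if $j_G\simeq V_G^{-1}$.

\begin{theoremletter}\label{th:B}
Let $G$ and $H$ be amenable and let $\varphi$ be a gauge. Assume that $\varphi$ or $j_G\circ V_H$ is strongly sublinear, and consider the condition
\begin{equation}\label{eq:star}
\int_1^\infty\frac{\mathrm{d}\varphi(r)}{j_G(V_H(r))}<\infty.\tag{$*$}
\end{equation}
\begin{enumerate}
\item If \eqref{eq:star} holds, there is a $(\varphi,\ld^0)$-integrable coupling from $G$ to $H$. If both groups are discrete, it can be taken to be an orbit equivalence.
\item If $G$ or $H$ is tight and such a coupling exists, then \eqref{eq:star} holds.
\end{enumerate}
\end{theoremletter}

The theorem applies to $\varphi(t)=t^p$ for all $0<p<1$, with no regularity assumption on growth or profile. For instance, the lamplighter group $\Z/2\wr\Z$ has an $(\ld^p,\ld^0)$ coupling to an amenable group $H$ exactly when $\int^\infty r^{p-1}/\log V_H(r)\dd r<\infty$. For targets of polynomial growth we can treat all gauges.

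\begin{corollaryletter}\label{cor:C}
Let $H$ have polynomial growth of degree $k$, and let $G$ be amenable with $V_G(n)\not\preccurlyeq n^k$. If $k\geq2$, assume that $G$ is discrete or has polynomial growth. For every gauge $\varphi$, there is a $(\varphi,\ld^0)$-integrable coupling from $G$ to $H$ if and only if
\[
\int_1^\infty\frac{\mathrm{d}\varphi(r)}{j_G(r^k)}<\infty.
\]
\end{corollaryletter}

With $H=\Z$, this gives the exact answer behind \cite[Question~1.2]{DKLMT} for every amenable group whose growth is not linear. From $\Z^n$ to $\Z^m$ the test reads $\int_1^\infty\varphi(r)r^{-1-m/n}\dd r<\infty$, which contains the classification of \cite{Jiao}.

\paragraph{Two-sided couplings.}
Call $G$ \emph{controlled} if, for some $C$ and every $n$, the ball of radius $Cn$ contains a set whose boundary-to-volume ratio is at most $1/n$. Controlled groups are tight. Groups of polynomial growth are controlled. So are polycyclic groups, unimodular amenable connected Lie groups, solvable Baumslag--Solitar groups, and $F\wr\Z$ for $F$ finite \cite{Tes}.

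\begin{theoremletter}\label{th:D}
If $G$ and $H$ are controlled, there is a single coupling between them that is $(\varphi,\psi)$-integrable for all strongly sublinear gauges with
\[
\int_1^\infty\frac{\mathrm{d}\varphi(r)}{V_G^{-1}(V_H(r))}<\infty\qquad\text{and}\qquad\int_1^\infty\frac{\mathrm{d}\psi(r)}{V_H^{-1}(V_G(r))}<\infty.
\]
No coupling is $(\varphi,\psi)$-integrable for any other pair of strongly sublinear gauges. In particular, two controlled groups of exponential growth have a coupling that is $(\ld^p,\ld^p)$ for all $p<1$.
\end{theoremletter}

\paragraph{Limits of the criterion.}
The identity coupling shows that neither hypothesis can be dropped from Theorem~\ref{th:B}(2): take $G=H=\Z$ with $\varphi(t)=t$, or $G=H=\Z/2\wr\Z^2$ with $\varphi(t)=\sqrt t$. One might still hope that, for $p<1$, growth and isoperimetry are the only obstructions for every pair of amenable groups. This is false.

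\begin{theoremletter}\label{th:E}
There are finitely generated amenable groups $G$ and $H$ with $V_G\simeq V_H$ and $j_H\preccurlyeq j_G$, but with no $(\ld^{0.95},\ld^0)$ coupling from $G$ to $H$.
\end{theoremletter}

When neither group is tight, we do not determine the optimal integrability.

\paragraph{Main ingredients.}
We put an invariant random order of type $\Z$ on a net in each group, and match the two orders. For discrete groups these are the multiorders of \cite{DOWZ}. In $G$, neighbouring points must be close in the order. We achieve this with random partitions of the kind used in \cite{CKR,KT}, which need F\o lner sets but no tilings.

In $H$, an interval of length $V_H(r)$ must typically have diameter about $r$. This is the main difficulty, because F\o lner sets may be thin at intermediate scales. In Lemma~\ref{lem:tile} we minimize an expansion ratio, as in Petridis's proof of Pl\"unnecke's inequalities \cite{Pet}, and we choose the target value of the ratio at random. The resulting F\o lner set is unlikely to be thin at any given scale.

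\paragraph{Outline of the paper.}
Section~\ref{sec:prel} contains preliminaries, and Theorem~\ref{th:A} is proved in Section~\ref{sec:obs}. The two orders are built in Sections~\ref{sec:nets} and~\ref{sec:fill}, and combined in Section~\ref{sec:crit}. Section~\ref{sec:ex} proves Theorem~\ref{th:E}.

\section{Preliminaries}\label{sec:prel}

\subsection{Conventions and notations}

Each group has a Haar measure $\la$ and an open, relatively compact, symmetric generating set $S\ni e$. We write $B(n)=S^n$ with $B(0)=\{e\}$, $|g|$ for the word length, and $d(g,g')=|g^{-1}g'|$. For $r\geq1$ we set $V(r)=\la(B(\lfloor r\rfloor))$, and we put $V^{-1}(v)=\min\{n\geq1:V(n)\geq v\}$. The relation $f\preccurlyeq g$ means that $f(t)\leq Cg(Ct)$ for large $t$, and $\simeq$ is the associated equivalence. The constants $c,C>0$ may change from line to line.

If $u\colon G\to[0,\infty]$ is measurable, symmetric and subadditive, then averaging $u(s)\leq u(st)+u(t)$ over $t\in S$ gives
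\begin{equation}\label{eq:avg}
\sup_Su\leq\frac2{\la(S)}\int_{S^2}u\dd\la.
\end{equation}
For integers $n,t\geq1$ we have $\one_{B(nt)}*\one_{B(3t)}\geq V(t)$ on $B((n+1)t)$. Integrating gives Ruzsa's inequality
\begin{equation}\label{eq:ruzsa}
V((n+1)t)\leq\frac{V(3t)}{V(t)}\,V(nt).
\end{equation}
In particular $V(n+1)\leq CV(n)$.

\begin{lemma}\label{lem:growth}
In each of the following cases there is $c>0$ such that $\la(A^n)\geq cn^{\delta}\la(A)$ for all $n\geq1$ and all open, relatively compact, symmetric $A\supset S$:
\begin{enumerate}
\item[(a)] $\delta=1$;
\item[(b)] $\delta=\log_34$, if $V_G(n)\not\preccurlyeq n$;
\item[(c)] any $\delta\geq1$, if $G$ is discrete and not virtually nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the word metric of $A$. For every $L$ there is a geodesic $(x_i)_{|i|\leq L}$ with $x_0=e$. The balls of radius $n$ around $x_0$ and $x_{\pm(2n+1)}$ are disjoint, so $\la(A^{3n+1})\geq3\la(A^n)$. Iterating gives (a).

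For (b) we use a tripod argument, as in \cite{BFT}. Suppose that $\la(A^{3n+1})<4\la(A^n)$ for some $n$. Given $R$, take $L=2R+2n+1$. Suppose that $z\in A^R$ is at distance more than $2n$ from the geodesic. Let $x_i$ be a nearest point to $z$, so that $|i|\leq2R$. Let $z'$ be the point at distance $2n+1$ from $x_i$ on a shortest path to $z$. The balls of radius $n$ around $z'$, $x_i$ and $x_{i\pm(2n+1)}$ are disjoint and lie in $x_iA^{3n+1}$, a contradiction. Hence $A^R$ is covered by $2L+1$ translates of $A^{2n}$, and the growth is linear. So in case (b) we have $\la(A^{3n+1})\geq4\la(A^n)$ for all $n$, and we iterate.

Case (c) follows from \cite[Corollary~11.5]{BGT}: for each $\delta$ there is $n_0$ such that a group with a finite symmetric generating set $A\ni e$ satisfying $|A^n|\leq n^\delta|A|$ for some $n\geq n_0$ is virtually nilpotent.
\end{proof}

\subsection{Quantitative measure equivalence}

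As in \cite{CP}, a coupling is a standard measure space $(\Omega,\mu)$ with commuting actions $*$ of $G$ and $H$, together with equivariant identifications
\[
(\Omega,\mu)\cong(G\times X_G,\la_G\otimes\nu_G)\cong(H\times X_H,\la_H\otimes\nu_H),
\]
where $\nu_G$ and $\nu_H$ are finite. After discarding null sets, these are Borel bijections \cite{KKR}, and we view $X_G$ and $X_H$ as subsets of $\Omega$. The relation $g\cdot x=\alpha(g,x)*g*x\in X_H$ defines the cocycle $\alpha$ and a $\nu_H$-preserving action of $G$ on $X_H$. The cocycle $\beta$ is defined symmetrically. For discrete groups, a coupling with $X_G=X_H$ is an orbit equivalence.

Let $\varphi$ be non-decreasing with $\varphi(2t)=O(\varphi(t))$. The cocycle $\alpha$ is $\varphi$-integrable if
\[
\sup_{s\in S_G}\int_{X_H}\varphi(|\alpha(s,x)|)\dd\nu_H(x)<\infty.
\]
By the cocycle identity, this does not depend on the generating sets, and it implies $\E\varphi(\Delta)<\infty$.

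\subsection{Isoperimetric profile}

For a Borel set $F$ with $0<\la(F)<\infty$, put
\[
\eps(F)=\sup_{s\in S}\frac{\la(Fs\triangle F)}{\la(F)},\qquad j(v)=\max\Big(1,\ \sup_{0<\la(F)\leq v}\frac1{\eps(F)}\Big).
\]
By the coarea formula and \eqref{eq:avg}, $j_G$ is equivalent to the profile $j_{1,G}$ of \cite{CP}. It is unbounded exactly when $G$ is amenable. Note that $\la(Fg\triangle F)\leq|g|\eps(F)\la(F)$.

We have $\int\la(F\cap Fg)\dd g=\la(F)^2$. So if $\la(F)\leq V(n)/2$, some $g\in B(n)$ satisfies $\la(Fg\triangle F)\geq\la(F)$. Thus $j(V(n)/2)\leq n$, and Lemma~\ref{lem:growth}(a) gives $j\leq CV^{-1}$.

The group is \emph{controlled} if each $B(Cn)$ contains a set $F$ with $\eps(F)\leq1/n$. This clearly implies tightness. A group of polynomial growth has $V(n)\simeq n^k$ for some integer $k$ (see \cite{Bre}). By the pigeonhole principle one of the balls $B(i)$, $n\leq i\leq2n$, has $\eps(B(i))\leq C/n$, so such a group is controlled.

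The next statement shows that the doubling hypothesis on $j_G$ made in \cite{Cor,CP} always holds. Related profile estimates for finitely generated groups are given by Mukherjee \cite{Muk}, and we claim no novelty for the discrete case.

\begin{proposition}\label{prop:reg}
In each case of Lemma~\ref{lem:growth}, we have $j(Kv)\leq CK^{1/\delta}j(v)$ for all $K\geq1$ and $v>0$.
\end{proposition}

\begin{proof}
Let $w=\la(F)\leq Kv$ and $\eps=\eps(F)$. We choose below an integer $k\geq2$ with $k\leq CK^{1/\delta}$, and we show that $1/\eps\leq Ckj(v)$. We may assume that $k\eps\leq1$.

The function $\phi(g)=\la(F\cap Fg)/w$ is continuous, vanishes at infinity and has integral $w$. Moreover $1-\phi$ is symmetric, subadditive and at most $\eps/2$ on $S$. For $1/k\leq t\leq1/2$, the set $A_t=\{1-\phi<t\}$ therefore contains $S$ and satisfies $A_t^{\lfloor1/(2t)\rfloor}\subset A_{1/2}$. Since $\la(A_{1/2})\leq2w$, Lemma~\ref{lem:growth} gives $\la(A_t)\leq Ct^\delta w$. Hence
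\[
\int\phi^k\leq2^{1-k}w+\sum_{i\geq1}e^{1-i}\la(A_{\min(i/k,1/2)})\leq C_1k^{-\delta}w.
\]
Take $k=\max(2,\lceil(2C_1K)^{1/\delta}\rceil)$, so that $\int\phi^k\leq v/2$.

For $a\in G^{k-1}$ let $F_a=F\cap a_1F\cap\dots\cap a_{k-1}F$. Fubini's theorem gives $\int\la(F_a\cap F_ag)\dd a=w^k\phi(g)^k$. Consequently
\[
\int\la(F_a)\dd a=w^k,\qquad\int\la(F_a)^2\dd a\leq\frac v2w^k,\qquad\int\la(F_ag\triangle F_a)\dd a\leq k\eps|g|w^k.
\]
By the first two relations, the sets with $\la(F_a)\leq v$ carry mass at least $w^k/2$. By \eqref{eq:avg}, each of them satisfies $\la(F_a)\leq Cj(v)\int_{S^2}\la(F_ag\triangle F_a)\dd g$. Integrating in $a$ gives $1\leq Cj(v)k\eps$.
\end{proof}

In particular, a tight group satisfies $V^{-1}\leq Cj$ and $j(V(r))\geq cr$.

\section{Obstructions at every scale}\label{sec:obs}

\begin{proof}[Proof of Theorem~\ref{th:A}]
Fix $k$ such that $Z=(S_H*X_H)\cap(B_G(k)*X_G)$ has positive measure. By unimodularity, every $\omega\in\Omega$ satisfies
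\begin{equation}\label{eq:Z}
\la_G\{g:g*\omega\in Z\}\leq V_G(k),\qquad\la_H\{h:h*\omega\in Z\}\leq\la_H(S_H).
\end{equation}

\textbf{Step 1: volume growth.} For $y\in X_H$ let $z(y)=\la_H\{t\in S_H:t*y\in Z\}$. Then $z\leq\la_H(S_H)$ and $\int z\dd\nu_H=\mu(Z)$. Let $r\geq1$ be an integer; this case suffices. If $|\alpha(g,y)|\leq r$, then
\[
\int_{B_H(r+1)}\one_Z(h*g*y)\dd h\geq z(g\cdot y).
\]
Integrating over $g\in B_G(n)$ and $y\in X_H$, and using \eqref{eq:Z}, we get
\[
\nu_H(X_H)V_G(k)V_H(r+1)\geq V_G(n)\Big(\mu(Z)-\la_H(S_H)\sup_{|g|\leq n}\nu_H(|\alpha(g,\cdot)|>r)\Big).
\]
The function $g\mapsto\int\min(1,|\alpha(g,y)|/r)\dd\nu_H$ is symmetric and subadditive. By \eqref{eq:avg}, the supremum above is at most $Cn\ell(r)$. So there are constants $c_0,C_0$ such that $n\ell(r)\leq c_0$ implies $V_G(n)\leq C_0V_H(r)$. By Lemma~\ref{lem:growth}(a), the latter fails when $n$ is a large constant multiple of $V_G^{-1}(V_H(r))$. This proves the first inequality.

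\textbf{Step 2: isoperimetric profile.} As $\ell(2)>0$ by Step~1, we may assume that $j_H(v)>2$. Choose $F\subset H$ with $w=\la_H(F)\leq v$ and $\eps(F)\leq2/j_H(v)$. Let $W=F*X_H$. For $g\in G$,
\begin{equation}\label{eq:W}
\mu((g*W)\triangle W)=\int\la_H(F\alpha(g,y)^{-1}\triangle F)\dd\nu_H\leq2w\int\min\Big(1,\frac{|\alpha(g,y)|}{j_H(v)}\Big)\dd\nu_H.
\end{equation}
For $x\in X_G$ put $W_x=\{g:g^{-1}*x\in W\}$, and let $X'=\{x:\la_G(W_x)\leq Kw\}$ for a constant $K$ chosen below. Since $\mu(W)=w\nu_H(X_H)$, we have $\nu_G(X_G\setminus X')\leq\nu_H(X_H)/K$.

We claim that the slices over $X'$ carry a definite part of $W$. Let $u(\omega)=\int_F\one_Z(h^{-1}*\omega)\dd h$. By \eqref{eq:Z}, $u\leq\la_H(S_H)$, and the integral of $u$ along any $G$-orbit is at most $wV_G(k)$. For a point $t*y\in Z$, with $t\in S_H$ and $y\in X_H$, the set of $h\in F$ with $ht*y\in W$ has measure $\la_H(F\cap Ft^{-1})\geq w/2$. Hence $\int_Wu\dd\mu\geq w\mu(Z)/2$. The orbits over $X_G\setminus X'$ contribute at most $wV_G(k)\nu_H(X_H)/K$ to this integral. For a large $K$, independent of $F$, we obtain
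\[
\int_{X'}\la_G(W_x)\dd\nu_G\geq cw.
\]
For $x\in X'$, \eqref{eq:avg} gives $\la_G(W_x)\leq Cj_G(Kv)\int_{S_G^2}\la_G(W_xg^{-1}\triangle W_x)\dd g$. The integral of $\la_G(W_xg^{-1}\triangle W_x)$ over $X_G$ is the left side of \eqref{eq:W}. Thus $c\leq Cj_G(Kv)\,\ell(j_H(v))$, and Proposition~\ref{prop:reg} removes $K$.
\end{proof}

\begin{remark}\label{rem:CP}
If $\varphi$ is subadditive, or $t/\varphi(t)$ is non-decreasing, then $\varphi(r)\min(1,t/r)\leq2\varphi(t)$. So $\varphi(r)\ell(r)$ is bounded, which gives the first two assertions of Theorem~\ref{th:CP}.

Now let $\varphi$ be positive and non-decreasing, with $\varphi(t)=o(t)$ and $\E\varphi(\Delta)<\infty$. Consider the integers $r$ at which $\varphi(r)/r$ takes a record minimum. For these, $\varphi(r)\min(1,\Delta/r)\leq\varphi(\Delta)$, so $\varphi(r)\ell(r)\to0$ along them by dominated convergence. By Theorem~\ref{th:A}, $\varphi$ cannot dominate either critical function. This gives the last assertion.
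\end{remark}

\section{Couplings from ordered nets}\label{sec:nets}

\subsection{Ordered nets}

\begin{definition}
An \emph{ordered net} of $G$ is a probability measure-preserving Borel action $G\curvearrowright(X,\Prob)$, with the following data depending on $x\in X$ in a Borel and equivariant way:
\begin{itemize}
\item a set $N_x\subset G$ such that the sets $aU$, $a\in N_x$, are disjoint, where $U\subset S$ is a fixed neighbourhood of $e$;
\item a map $\pi_x\colon G\to N_x$ with $d(g,\pi_x(g))\leq2$;
\item a total order on $N_x$, isomorphic to that of $\Z$.
\end{itemize}
\end{definition}

Let $X_0=\{x:e\in N_x\}$. The map $(g,x)\mapsto(gx,g)$ identifies $G\times X_0$ with $\{(x,a):a\in N_x\}$. The measure $\Prob\otimes\text{counting}$ on the latter is $G$-invariant, so it corresponds to $\la\otimes\Prob_0$ for a finite measure $\Prob_0$, the \emph{Palm measure}. For an equivariant subset $E_x\subset N_x$, the number $\Prob_0(e\in E_x)$ is its \emph{intensity}, that is, its expected number of points per unit volume.

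We use the mass transport principle for unimodular groups \cite{Last}: under an equivariant transport, the expected masses sent and received per unit volume are equal.

For $x\in X_0$, let $\gamma_n(x)$ be the $n$-th successor of $e$ in $N_x$, for $n\in\Z$. For $x\in X$, let $\sn(g,x)\in\Z$ be the signed number of steps from $\pi_x(e)$ to $\pi_x(g^{-1})$.

\begin{lemma}\label{lem:couple}
Ordered nets $X$ of $G$ and $Y$ of $H$ give a coupling with $(X_H,\nu_H)=(X\times Y_0,\Prob\otimes\Prob_0)$ and
\[
\alpha(g,(x,y))=\gamma_{\sn(g,x)}(y)^{-1},
\]
and symmetrically for $\beta$. If both nets are the whole groups and both maps $\pi$ are the identity, then $X_G=X_H$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of triples $(x,y,\sigma)$, where $\sigma\colon N_x\to N_y$ is an increasing bijection. Give it the measure $\Prob\otimes\Prob\otimes\text{counting}$. The action $(g,h)*(x,y,\sigma)=(gx,hy,h\sigma g^{-1})$ preserves this measure.

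The map $\sigma$ is determined by $b=\sigma(\pi_x(e))\in N_y$. So $\Omega$ is identified with $X\times\{(y,b):b\in N_y\}$, hence $H$-equivariantly with $H\times X\times Y_0$, and the measure becomes $\la_H\otimes\Prob\otimes\Prob_0$. Thus $X_H=\{\sigma(\pi_x(e))=e\}$. Applying $g$ to a point of $X_H$ changes $b$ into $\sigma(\pi_x(g^{-1}))=\gamma_{\sn(g,x)}(y)$, which gives the formula. The roles of $G$ and $H$ are symmetric. In the last case both domains equal $\{\sigma(e)=e\}$.
\end{proof}

\subsection{Random partitions}

We always start from the following random net $N$, whose points carry distinct real \emph{marks}. If $G$ is discrete, take $N=G$, $\pi=\mathrm{id}$, and independent uniform marks.

Otherwise, take a Poisson process on $G\times(0,\infty)$ with intensity $\la\otimes\mathrm{d}t$. Accept a point $(a,t)$ if no accepted point $(a',t')$ has $t'<t$ and $a'\in aS$. This recursion is well defined, since the expected number of descending chains of length $n$ from $(a,t)$ is $(t\la(S))^n/n!$. Let $N$ be the set of accepted positions, marked by their times. The sets $aU$ are disjoint when $UU^{-1}\subset S$. Every non-empty open set contains a Poisson position, so $NS^2=G$. Let $\pi(g)$ be the point of $N\cap gS^2$ with least mark.

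Let $T$ be a relatively compact Borel set of positive measure. Take a new independent Poisson process on $G\times(0,\infty)$. Label each $x\in N$ by the earliest point $(a,t)$ with $x\in aT$. This defines an invariant random partition $\cQ(T)$ of $N$, each of whose cells lies in a translate of $T$. The time of the label of $x$ is exponential with rate $\la(T)$. Given $N$, for $x,x'\in N$,
\begin{equation}\label{eq:sep}
\Prob(\cQ(T)\text{ separates }x,x')=\frac{\la(xT^{-1}\triangle x'T^{-1})}{\la(xT^{-1}\cup x'T^{-1})}\leq\eps(T)\,d(x,x').
\end{equation}

Suppose now that $(\cP_i)$ is a sequence of increasingly coarse invariant random partitions of $N$ into finite cells, starting with singletons, and that any two points eventually share a cell. In each cell of $\cP_i$, order the cells of $\cP_{i-1}$ by their least marks. This defines an order on $N$ in which every cell is an interval. There is almost surely no first or last point, since such a point would give a finite invariant measure on $G$. So we obtain an ordered net.

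\subsection{An order for the source group}

\begin{proposition}\label{prop:source}
An amenable group $G$ has an ordered net such that
\[
\Prob(|\sn(s,\cdot)|>t)\leq C/j_G(t)\qquad\text{for all }s\in S\text{ and }t>0.
\]
\end{proposition}

\begin{proof}
For $k\geq2$ choose $F_k$ with
\begin{equation}\label{eq:Fk}
\eps(F_k)\leq2^{-k},\qquad j(\la(F_k))\leq C2^k.
\end{equation}
To do so, let $v$ be the least number $2^i$, $i\in\Z$, with $j(v)>2^k$. Then $j(v)\leq C2^k$ by Proposition~\ref{prop:reg}, and we can take $\la(F_k)\leq v$.

We first smooth $F_k$. The function $f(g)=\la(F_k\cap gS)/\la(S)$ is continuous, vanishes at infinity, and satisfies $\|f-\one_{F_k}\|_1\leq2^{-k}\la(F_k)$. So $T_k=\{f>1/2\}$ is a relatively compact subset of $F_kS$ with $\la(T_k\triangle F_k)\leq2^{1-k}\la(F_k)$. It follows that $\eps(T_k)\leq10\cdot2^{-k}$. Each $g\in T_kS$ satisfies $\la(F_k\cap gS^2)>\la(S)/2$, so Markov's inequality gives $\la(T_kS)\leq C\la(F_k)$. Therefore every translate of $T_k$ contains at most $w_k:=C\la(F_k)$ points of $N$.

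Take the partitions $\cQ(T_k)$ with independent Poisson processes, and let $\cP_k$ be the common refinement of the $\cQ(T_i)$, $i\geq k$. By \eqref{eq:sep}, $\cP_k$ separates $x$ and $x'$ with probability at most $20\cdot2^{-k}d(x,x')$. Preceded by the partition into singletons, these partitions define an ordered net. Since $d(\pi(e),\pi(s^{-1}))\leq5$, we get
\[
\Prob(|\sn(s,\cdot)|>w_k)\leq100\cdot2^{-k}.
\]
By \eqref{eq:Fk} and Proposition~\ref{prop:reg}, $j(w_k)\leq C_12^k$. Given $t$, take the largest $k\geq2$ with $C_12^k<j(t)$; if there is none, the claim is trivial. Then $w_k<t$ and $2^{-k}\leq2C_1/j(t)$.
\end{proof}

\section{Filling orders for the target group}\label{sec:fill}

In this section the group is $H$, and $\kappa\colon[1,\infty)\to[1,\infty)$ is non-decreasing.

\begin{definition}
An ordered net is \emph{$\kappa$-filling} if, for each $\rho=4^i$ with $i\geq1$, there is a positive measurable function $v_\rho$ on $X_0$ such that
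\begin{align}
\Prob_0(v_\rho<V(r))&\leq C\kappa(\rho)\,r/\rho&&\text{for all integers }r\geq1,\label{eq:F1}\\
\Prob_0(|\gamma_n|>C\rho)&\leq C_a\Big(\frac1\rho+\int\min(1,|n|/v_\rho)^a\dd\Prob_0\Big)&&\text{for all }n\in\Z,\ 0<a<1.\label{eq:F2}
\end{align}
The constants must be independent of $\rho$, $r$ and $n$.
\end{definition}

One should think of $v_\rho$ as the volume that the order fills before moving a distance $\rho$.

\subsection{F\o lner sets that are thick at most scales}

Let $\cov(T,\rho)$ be the least number of left translates of $B(\rho)$ that cover $T$.

\begin{lemma}\label{lem:tile}
Let $H$ be amenable, $\kappa$ unbounded, and $0<\eta\leq1/2$. There is a random relatively compact Borel set $T$ of positive measure, taking finitely many values, such that $\eps(T)\leq8\eta$ and, for all integers $r\geq1$ and $\rho\geq100r$,
\[
\Prob\Big(T\not\subset B(\rho)\ \text{ and }\ \cov(T,\rho)>\frac{\la(T)}{V(r)}\Big)\leq240\,\kappa(r)\frac r\rho.
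\]
\end{lemma}

\begin{proof}
\textbf{Step 1: the base scale.} Let $t_0$ be the least integer $t\geq1$ with $V(3t)\leq e^{6\eta\kappa(t)t}V(t)$. It exists because $V(3t)\leq e^{Ct}V(t)$ and $\kappa$ is unbounded. Put $b=6t_0$. By minimality and by \eqref{eq:ruzsa},
\begin{equation}\label{eq:base}
V(3r)>e^{6\eta r}V(r)\quad(r<t_0),\qquad V(r)\leq e^{6\eta\kappa(r)r}V(b)\quad(r\geq t_0).
\end{equation}

\textbf{Step 2: a minimizer.} For $i\geq1$ define
\[
M(i)=\inf\Big\{\frac{\la(AB(b))}{\la(A)}:A\subset\overline{B(i)}\text{ Borel},\ \la(A)>0\Big\},\qquad h(i)=\frac{\log M(i)}b.
\]
The function $h$ is non-increasing. It tends to $0$ by Leptin's form of the F\o lner condition \cite{EG}.

The infimum is attained by a compact set. Indeed, $B(b)$ is open, so passing to the closure does not change $AB(b)$. For the Hausdorff topology on compact subsets of $\overline{B(i)}$, the function $\la(A)$ is upper semicontinuous, while $\la(AB(b))$ is lower semicontinuous and at least $V(b)$.

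Choose $\xi$ uniformly in $[\eta/2,\eta]$. Let $D$ be the least $i$ with $h(i)\leq\xi$; it takes finitely many values. Let $T_0$ be a fixed compact minimizer for $M(D)$.

Let $i_0$ be the least maximizer of $e^{-2\eta i}\la(T_0B(i))$ over $0\leq i\leq b$, and put $T=T_0B(i_0)$. Since $\la(T_0B(b))\leq e^{\eta b}\la(T_0)$, comparison with $i=0$ gives $i_0\leq b/2$. Therefore
\begin{equation}\label{eq:nbhd}
\la(TB(t))\leq e^{2\eta t}\la(T)\qquad(0\leq t\leq b/2).
\end{equation}
In particular $\eps(T)\leq2(e^{2\eta}-1)\leq8\eta$.

\textbf{Step 3: the case $r<t_0$.} Take a maximal family of disjoint balls $xB(3r)$ with $x\in T$. By \eqref{eq:nbhd} and \eqref{eq:base}, it has at most $e^{6\eta r}\la(T)/V(3r)<\la(T)/V(r)$ members. The balls $xB(6r)$ cover $T$, so the event in the statement is empty.

\textbf{Step 4: expansion inside $T_0$.} For $A\subset T_0$ let $A^+=T_0\cap AB(2b)$. The sets $AB(b)$ and $(T_0\setminus A^+)B(b)$ are disjoint subsets of $T_0B(b)$. The second has measure at least $M(D)\la(T_0\setminus A^+)$. Since $T_0$ is a minimizer,
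\begin{equation}\label{eq:hall}
\la(AB(b))\leq M(D)\la(A^+)\leq e^{\xi b}\la(A^+).
\end{equation}
Fix $x\in T_0$ and let $A_q=T_0\cap xB(2qb)$, so that $A_q^+\subset A_{q+1}$. We have $\la(A_0B(b))=V(b)$. For $q\geq1$, left invariance gives $\la(A_qB(b))\geq M(2qb)\la(A_q)$. Iterating \eqref{eq:hall}, we find for every $Q\geq1$ that
\begin{equation}\label{eq:thick}
\la(T_0\cap xB(2Qb))\geq V(b)\,e^{-\eta b}\exp\big((Q-1)b\,(h(2Qb)-\xi)\big).
\end{equation}

\textbf{Step 5: the case $r\geq t_0$.} Let $Q=\lfloor(\rho-b)/(4b)\rfloor$. Since $\rho\geq100t_0>15b$, we have $(Q-1)b\geq\rho/10$. Suppose that the event in the statement occurs.

If $D\leq2Qb$, then $T\subset B(2Qb+1+b/2)\subset B(\rho)$, which is excluded. Hence $h(2Qb)>\xi$.

Take a maximal family of disjoint balls $xB(2Qb)$ with $x\in T_0$. The balls $xB(4Qb+b)\subset xB(\rho)$ cover $T$. So the family has more than $\la(T_0)/V(r)$ members, and the left side of \eqref{eq:thick} is less than $V(r)$ for one of them. Using \eqref{eq:base} and $b\leq6r$, we obtain
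\[
0<h(2Qb)-\xi<120\,\eta\,\kappa(r)\,r/\rho.
\]
The number $h(2Qb)$ is deterministic, and $\xi$ has density at most $2/\eta$. The bound follows.
\end{proof}

\subsection{Construction of the orders}

\begin{proposition}\label{prop:fill}
If $H$ is amenable and $\kappa$ is unbounded, then $H$ has a $\kappa$-filling ordered net.
\end{proposition}

\begin{proof}
\textbf{Step 1: the tiles.} Let $T_1,T_2,\dots$ be independent sets given by Lemma~\ref{lem:tile}, with parameters $\eta_k\leq2^{-k}$. Let $\cQ_k=\cQ(T_k)$, with independent Poisson processes. Let $R_k$ be the least $R\geq1$ with $T_k\subset B(R)$, and let $\bar R_k$ be its largest possible value.

If $|g|=2R_k+1$, then $T_kg\cap T_k=\emptyset$, so $8\eta_k(2R_k+1)\geq2$. By this and \eqref{eq:sep}, we can choose the $\eta_k$ successively so small that the following hold.
\begin{enumerate}
\item[(i)] $R_{k+1}>\bar R_k$ always.
\item[(ii)] Given $N$, the tiles and a point $x\in N$, the probability that some $\cQ_{k'}$ with $k'>k$ separates two points of $N\cap xB(2\bar R_k)$ is at most $1/\bar R_k$.
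\end{enumerate}

\textbf{Step 2: the partitions.} For $i\geq0$ put $\rho_i=4^i$ and $k(i)=\min\{k:R_k>\rho_i\}$. Let $\cC_i$ be the common refinement of the $\cQ_k$ with $k\geq k(i)$. These partitions get coarser with $i$. By \eqref{eq:sep} and the Borel--Cantelli lemma, any two points eventually share a cell.

For each possible value of $T_{k(i)}$, fix a Borel partition of it into $\cov(T_{k(i)},\rho_i)$ sets of diameter at most $2\rho_i$. A cell of $\cC_i$ has a $\cQ_{k(i)}$-label $(a,t)$ and lies in $aT_{k(i)}$. Cut it along the translate by $a$ of the fixed partition. This gives a refinement $\cB_i$ of $\cC_i$.

We now define nested partitions $\cP_i$, where $\cP_i$ refines $\cC_i$ and has cells of diameter at most $6\rho_i$. Let $\cP_0$ consist of singletons. For $i\geq1$, put $\cP_i'=\cP_{i-1}$ if $k(i)=k(i-1)$, and $\cP_i'=\cC_{i-1}$ otherwise. In the second case $R_{k(i-1)}\leq\rho_i$. So in both cases $\cP_i'$ is coarser than $\cP_{i-1}$, refines $\cC_i$, and has cells of diameter at most $2\rho_i$. Form $\cP_i$ by merging those cells of $\cP_i'$ whose points of least mark lie in the same cell of $\cB_i$. It has the required properties.

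The second case occurs infinitely often, so any two points eventually share a cell of $\cP_i$. We thus obtain an ordered net.

\textbf{Step 3: the estimates.} Fix $\rho=\rho_i$. Write $k=k(i)$ and $T=T_k$, and set $v_\rho=\la(T)/\cov(T,\rho)$. By (i), the random index $k$ takes at most two values. Also $T\not\subset B(\rho)$ by the definition of $k$. So Lemma~\ref{lem:tile} gives \eqref{eq:F1} for $r\leq\rho/100$. For larger $r$ it is trivial.

For \eqref{eq:F2}, condition on the tiles. Let $E$ be the set of points of $N$ whose $n$-th successor is not in the same cell of $\cP_i$. Its intensity bounds $\Prob_0(|\gamma_n|>6\rho)$. Cells are intervals, so each contains at most $|n|$ points of $E$. Fix $L\geq1$, and split $E$ into three parts.
\begin{itemize}
\item Points whose $\cQ_k$-label has time greater than $L/\la(T)$. They have intensity at most $Ce^{-L}$.
\item Points $x$ for which the event in (ii) occurs. They have intensity at most $C/\rho$, since $\bar R_k>\rho$.
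\item The remaining points. The $\cQ_k$-cell of such a point is a cell of $\cC_i$. It is therefore a union of at most $\cov(T,\rho)$ cells of $\cP_i$.
\end{itemize}
Let each point of the third part send unit mass to its label. The labels involved have intensity at most $L/\la(T)$, and each receives at most $|n|\cov(T,\rho)$. So the third part has intensity at most $L|n|/v_\rho$.

If $0<|n|\leq v_\rho/e$, take $L=\log(v_\rho/|n|)$. The total is then at most $C_a(1/\rho+(|n|/v_\rho)^a)$. For the other values of $n$ the required bound is trivial. Averaging over the tiles gives \eqref{eq:F2}.
\end{proof}

\begin{proposition}\label{prop:both}
If the group is controlled, the ordered net of Proposition~\ref{prop:source} can be chosen to be $\kappa$-filling with $\kappa\equiv1$.
\end{proposition}

\begin{proof}
Choose $F_k\subset B(C2^k)$ with $\eps(F_k)\leq2^{-k}$. Then \eqref{eq:Fk} holds, because $j\leq CV^{-1}$. The cells of $\cP_k$ have diameter at most $C2^k$. For $\rho=2^k$, let $P$ be the cell of $e$ in $\cP_k$, and put $v_\rho=2V(2)|P|$.

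Each cell $P'$ has at most $\min(|n|,|P'|)$ points whose $n$-th successor lies outside it. Let each of them spread unit mass evenly over its cell. Mass transport gives $\Prob_0(\gamma_n\notin P)\leq\int\min(1,|n|/|P|)\dd\Prob_0$, and \eqref{eq:F2} follows.

The set $N\cap B(r+2)$ has at least $V(r)/V(2)$ points. Given $N$, each of them lies outside $P$ with probability at most $Cr/\rho$. If $v_\rho<V(r)$, more than half of them lie outside $P$. Markov's inequality gives \eqref{eq:F1}.
\end{proof}

\section{The integral criteria}\label{sec:crit}

Given a non-decreasing unbounded function $J\colon(0,\infty)\to[1,\infty)$, set
\[
\theta(t)=\begin{cases}1,&0\leq t<1,\\1/J(V_H(t)),&t\geq1,\end{cases}\qquad\bar\theta(r)=\frac1r\int_0^r\theta(t)\dd t.
\]

\begin{proposition}\label{prop:tail}
Suppose that $J\leq Cj_G$ and that $J$ is strongly sublinear. Couple an ordered net of $G$ as in Proposition~\ref{prop:source} with a $\kappa$-filling ordered net of $H$. Then
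\[
\sup_{s\in S_G}\nu_H(|\alpha(s,\cdot)|>r)\leq C\kappa(r)\bar\theta(r)\qquad(r\geq1).
\]
\end{proposition}

\begin{proof}
Since $J\geq1$ is monotone, the inequality $J(Kt)\leq CK^qJ(t)$ extends to all $t>0$. Fix $a$ with $q<a<1$. For $v>0$,
\[
\E\min(1,|\sn(s,\cdot)|/v)^a=\int_0^1\Prob(|\sn(s,\cdot)|>uv)\dd(u^a)\leq\frac C{J(v)}\int_0^1u^{-q}\dd(u^a)\leq\frac{C}{J(v)}.
\]
The measure $\nu_H$ in Lemma~\ref{lem:couple} is a product. So \eqref{eq:F2} gives, for $\rho=4^i$,
\[
\nu_H(|\alpha(s,\cdot)|>C\rho)\leq\frac C\rho+C\int\frac{\mathrm{d}\Prob_0}{J(v_\rho)}.
\]
Let $\tau$ be the least integer $r\geq1$ with $V_H(r)>v_\rho$. Then $1/J(v_\rho)\leq\theta(\tau-1)$. By \eqref{eq:F1} and summation by parts,
\[
\int\theta(\tau-1)\dd\Prob_0\leq C\theta(\rho)+C\kappa(\rho)\sum_{r=1}^\rho(\theta(r-1)-\theta(r))\frac r\rho\leq C\kappa(\rho)\bar\theta(\rho).
\]
Finally, $r\bar\theta(r)$ is non-decreasing and at least $1$ for $r\geq1$. This absorbs the term $1/\rho$ and allows us to pass from $C\rho$ to every $r$.
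\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Write $\theta(r)=\Prob(Y>r)$ for a random variable $Y\geq1$, so that $\bar\theta(r)=\E\min(1,Y/r)$. Put $\tilde\varphi(t)=\int_0^\infty\min(1,t/r)\dd\varphi(r)$. By Fubini's theorem,
\begin{equation}\label{eq:fub}
\int\theta\dd\varphi=\E\varphi(Y),\qquad\int\bar\theta\dd\varphi=\E\tilde\varphi(Y),\qquad\int\ell\dd\varphi=\E\tilde\varphi(\Delta).
\end{equation}
We use two elementary facts.
\begin{itemize}
\item If $\varphi$ is strongly sublinear, then $\tilde\varphi(t)=t\int_t^\infty\varphi(r)r^{-2}\dd r\leq C\varphi(t)$ for $t\geq1$.
\item If $J\circ V_H$ is strongly sublinear, then $\bar\theta\leq C\theta$.
\end{itemize}

\textbf{Sufficiency.} If the growth of $G$ is not linear, take $J=j_G$. It is strongly sublinear by Proposition~\ref{prop:reg} in case (b). Condition \eqref{eq:star} says that $\int\theta\dd\varphi<\infty$.

If the growth of $G$ is linear, then $j_G(V_H(r))\geq cr$. So it is $\varphi$ that is strongly sublinear, say with exponent $q_0$. Take $J(v)=\max(1,v)^q$ with $q_0<q<1$. As $V_H(r)\geq cr$, we again have $\int\theta\dd\varphi<\infty$.

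In all cases, the two facts and \eqref{eq:fub} give $\int\bar\theta\dd\varphi<\infty$. Choose an unbounded non-decreasing $\kappa\geq1$ with $\int_1^\infty\kappa\bar\theta\dd\varphi<\infty$. Propositions~\ref{prop:source}, \ref{prop:fill} and~\ref{prop:tail} give a coupling with
\[
\sup_{s\in S_G}\int\varphi(|\alpha(s,x)|)\dd\nu_H\leq C\varphi(1)+C\int_1^\infty\kappa\bar\theta\dd\varphi<\infty.
\]
For discrete groups it is an orbit equivalence, by Lemma~\ref{lem:couple}.

\textbf{Necessity.} Take $J=j_G$. We claim that $\ell\geq c\theta$. If $G$ is tight, this is the first inequality of Theorem~\ref{th:A}. If $H$ is tight, use the second with $v=V_H(r)$: since $j_H(v)\geq cr$, we have $\ell(j_H(v))\leq C\ell(r)$. For $r<1$ the claim follows from $\ell(1)>0$.

If $\varphi$ is strongly sublinear, then \eqref{eq:fub} gives
\[
\int\theta\dd\varphi\leq C\E\tilde\varphi(\Delta)\leq C\E\varphi(\Delta)<\infty.
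\]
If $j_G\circ V_H$ is strongly sublinear, then $\bar\theta\leq C\ell$. That is, $\E\min(Y,r)\leq C\E\min(\Delta,r)$ for all $r>0$. Every gauge is a positive mixture of the functions $\min(t,r)$, $0<r\leq\infty$. Hence $\E\varphi(Y)\leq C\E\varphi(\Delta)<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The group $H$ is tight, and $j_G(V_H(r))$ is comparable to $j_G(r^k)$ by Proposition~\ref{prop:reg}. To apply Theorem~\ref{th:B}, it suffices to have $j_G(Kv)\leq CK^{1/\delta}j_G(v)$ for some $\delta>k$. For $k=1$ this is case (b) of Proposition~\ref{prop:reg}. If $G$ has polynomial growth of degree $\delta>k$, it follows from $j_G(v)\simeq v^{1/\delta}$. Otherwise $G$ is discrete and not virtually nilpotent, and case (c) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:D}]
Use the ordered nets of Proposition~\ref{prop:both} for both groups. They do not depend on the gauges. Proposition~\ref{prop:tail} applies to both cocycles with $\kappa\equiv1$, and we conclude as in the sufficiency part above, because $j$ is comparable to $V^{-1}$ in both groups. Necessity is Theorem~\ref{th:B}(2). If both groups have exponential growth, then $V_G^{-1}(V_H(r))$ and $V_H^{-1}(V_G(r))$ are comparable to $r$.
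\end{proof}

\section{Growth and isoperimetry are not the only obstructions}\label{sec:ex}

Let $\mathfrak G$ be the first Grigorchuk group, and let $\mathcal X$ be the orbit of the ray $1^\infty$. Bartholdi and Erschler \cite{BE} showed that the permutational wreath product
\[
\Gamma=(\Z/2\wr_{\mathcal X}\mathfrak G)\wr_{\mathcal X}\mathfrak G
\]
has growth $\exp(n^a)$, where $a=1-(1-a_0)^2$ and $a_0=0.767\ldots$, so that $a<0.95$. We take
\[
G=\Z/2\wr\Z^2,\qquad H=\Gamma\times\Lambda,\qquad\text{where }\Lambda=\Z/2\wr\Z.
\]
Both groups are amenable and have exponential growth. We use the edge-isoperimetric inequality of \cite{Har}: a subset $A$ of a Hamming cube spans at most $\frac12|A|\log_2|A|$ edges.

\begin{proof}[Proof of Theorem~\ref{th:E}]
\textbf{Step 1: the profiles.} The usual F\o lner sets give $j_G(v)\succcurlyeq\sqrt{\log v}$.

The Schreier graph of $\mathcal X$ has at least $n$ points within distance $n$ of the base point. So $H$ contains a subgroup $(\Z/2)^{n^2}$ whose basis elements $e_i$ have length at most $Cn$. If $\eps(F)\leq1/(Cn)$, then $|F\cap Fe_i|\geq|F|/2$ for each $i$. Thus $F$ spans at least $n^2|F|/4$ edges in the cosets of this subgroup, which are cubes. It follows that $\log_2|F|\geq n^2/2$. Hence $j_H(v)\preccurlyeq\sqrt{\log v}\preccurlyeq j_G(v)$.

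\textbf{Step 2: no coupling.} Let $a<p<1$, and suppose that there is an $(\ld^p,\ld^0)$ coupling. Normalize $\nu_H$ to be a probability measure. By subadditivity, $\int|\alpha(g,x)|^p\dd\nu_H\leq C|g|$.

Choose $k$ such that $X'=X_H\cap(B_G(k)*X_G)$ has measure at least $0.99$. For each $x$, the map $\alpha(\cdot,x)$ is at most $V_G(k)$-to-one on $\{g:g\cdot x\in X'\}$. Indeed, $\alpha(g,x)=h$ then forces $g*(h*x)\in X'$, and a $G$-orbit meets $X'$ in at most $V_G(k)$ points.

Let $E\leq G$ be the cube of lamp configurations supported on $[1,n]^2$. Its basis elements $e_i$ have length at most $Cn$, and all its elements have length at most $Cn^2$. Let $K$ be a large constant, and put $R=Kn^{1/p}$ and $R'=Kn^{2/p}$. The group $\Lambda$ has a set $T$ with $\eps(T)\leq1/R$ and $|T|\leq e^{CR}$. Let $\cQ(T)$ be the corresponding random partition of $\Lambda$.

Choose $x\in X_H$ at random, independently of $\cQ(T)$, and put $f(g)=\alpha(g,x)^{-1}$. Call $g\in E$ \emph{good} if $g\cdot x\in X'$ and $|f(g)|\leq R'$. Each $g$ is bad with probability at most $0.01+CK^{-p}$. Partition $E$ by making the bad points singletons, and grouping the good points according to the $\cQ(T)$-cell of the $\Lambda$-coordinate of $f(g)$.

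We have $d(f(g),f(e_ig))=|\alpha(e_i,g\cdot x)|$. By \eqref{eq:sep}, an edge of the cube is cut with probability at most
\[
0.02+CK^{-p}+\int\min(1,|\alpha(e_i,y)|/R)\dd\nu_H(y)\leq0.02+CK^{-p}.
\]
Fix $K$ so that this is at most $1/2$.

On the other hand, every class has at most
\[
V_G(k)\,V_\Gamma(R')\,|T|=\exp\big(O(n^{2a/p}+n^{1/p})\big)=2^{o(n^2)}
\]
elements, because $p>a>1/2$. By the edge-isoperimetric inequality, only a proportion $o(1)$ of the edges of $E$ is uncut. This is a contradiction for large $n$.
\end{proof}

\end{document}
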